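\documentclass[reqno,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[a4paper,margin=2.8cm]{geometry}
\usepackage{amssymb,amsthm,mathtools,enumerate}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\Cu}{C^*_u}
\newcommand{\Cq}{C^*_{ql}}
\newcommand{\eps}{\varepsilon}

\title[Comparison in uniform Roe algebras]{Strict comparison in uniform Roe algebras and Riesz sequences near the critical density}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

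\begin{abstract}
We prove that the uniform Roe algebra of every metric space of bounded geometry has strict comparison, in the sense that inequalities between ranks imply Cuntz subequivalence to a full positive element. No amenability, exactness or dimension condition is required. In particular, all bounded quasitraces on these algebras are traces. For spaces with property A the whole Cuntz semigroup is almost unperforated, whereas this fails for a suitable expander. The positive results rest on a selection of Riesz sequences whose density is nearly optimal for all invariant means simultaneously. The counterexample comes from a corner that maps onto the continuous functions on a torus.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a metric space of bounded geometry, such as a finitely generated group or a connected graph of bounded degree. Its \emph{uniform Roe algebra} $\Cu(X)$ is the norm closure of the operators of finite propagation on $\ell^2(X)$. If a positive element $a$ of this algebra is Cuntz subequivalent to a positive element $b$, written $a\precsim b$, then the rank of $a$ is at most the rank of $b$ for every tracial state $\tau$. Here the rank is $d_\tau(a)=\lim_k\tau(a^{1/k})$. We are concerned with the converse implication
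\begin{equation}\label{eq:comparison}
 d_\tau(a)<d_\tau(b)\ \text{ for all tracial states }\tau
 \quad\Longrightarrow\quad a\precsim b ,
\end{equation}
which is known as \emph{strict comparison}. As $a\precsim b$ forces $a$ into the ideal generated by $b$, it is natural to require $b$ to be full.

Ranks in $\Cu(X)$ are densities, and \eqref{eq:comparison} has a concrete meaning. For instance, if $a$ is a spectral projection of a local operator on a graph and $b$ is the indicator function of a set $\Lambda$ of vertices, then $a\precsim b$ says that the spectral subspace can be sampled stably by local measurements, one for each point of $\Lambda$.

\subsection{Background and context}
The large-scale geometry of $X$ is closely tied to the structure of $\Cu(X)$. Tracial states exist precisely when $X$ is amenable, see \cite{Roe,ALLW}. The algebra is nuclear precisely when it is exact, and this happens precisely when $X$ has property A, see \cite{Sako2} and the references there. Unless $X$ is of a very special form, it has neither stable rank one nor cancellation \cite{LW}.

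General structure theory yields comparison up to a dimensional constant. Winter and Zacharias \cite{WZ} bounded the nuclear dimension of $\Cu(X)$ by the asymptotic dimension of $X$, and Robert \cite{Rob} showed that nuclear dimension at most $n$ gives a form of comparison in which $b$ is replaced by a sum of $n+1$ elements. For amenable groups, comparison without such a loss was recently obtained by Elliott, Li, Niu and Zhang.

\begin{theorem}[\cite{ELNZ}]\label{thm:ELNZ}
Let $\Gamma$ be a countable discrete amenable group. Then the uniform Roe algebra $\ell^\infty(\Gamma)\rtimes\Gamma$ has strict comparison.
\end{theorem}

Their proof uses exact tilings of $\Gamma$ by F\o lner sets. A general space has no such tilings. An expander, for example, has invariant means, but it cannot be cut into bounded pieces with small boundaries, and its uniform Roe algebra is not exact. For non-exact algebras there is a further difficulty. Comparison is governed by $2$-quasitraces, which are traces in the exact case \cite{Haa} but not in general, according to the recent preprint \cite{OAI}. To our knowledge, it has been open whether \eqref{eq:comparison} holds for all spaces of bounded geometry, and also whether these algebras can carry non-linear quasitraces.

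\subsection{Main results}
The first result answers both questions. It also applies to the algebra $\Cq(X)$ of quasi-local operators, which can be strictly larger than $\Cu(X)$ \cite{Oza}.

\begin{theorem}\label{thm:main}
Let $X$ be a metric space of bounded geometry, and let $A$ be a $C^*$-algebra with $\Cu(X)\subseteq A\subseteq\Cq(X)$.
\begin{enumerate}[(i)]
\item If $a,b\in(A\otimes\K)_+$, if $b$ is full, and if $d_\tau(a)<d_\tau(b)$ for every tracial state $\tau$ on $A$, then $a\precsim b$.
\item Every normalized $2$-quasitrace on $A$ is a tracial state, and is given by integrating the diagonal against an invariant mean on $X$.
\end{enumerate}
\end{theorem}

If $A$ has no tracial states, the rank condition in (i) is vacuous. For an amenable group, every non-zero quotient of $\Cu(X)$ has a tracial state, so fullness follows from the rank condition. In general it cannot be omitted (Example \ref{ex:full}). Part (i) passes to all quotients of $A$ (Corollary \ref{cor:quotient}), and it gives sharp density conditions for localized frames and Riesz sequences on arbitrary graphs of bounded degree (Corollary \ref{cor:frames}).

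For elements that are not full, the appropriate form of \eqref{eq:comparison} is \emph{almost unperforation} of the Cuntz semigroup: $a^{\oplus(k+1)}\precsim b^{\oplus k}$ for some $k\geq1$ should imply $a\precsim b$. Here the geometry of $X$ does matter.

\begin{theorem}\label{thm:unperforated}
\leavevmode
\begin{enumerate}[(i)]
\item If $X$ has bounded geometry and property A, then the Cuntz semigroup of $\Cu(X)$ is almost unperforated.
\item There is an expander $X$ such that the Cuntz semigroup of $\Cu(X)$ is not almost unperforated.
\end{enumerate}
\end{theorem}

\subsection{Methods}
We show that every positive element is squeezed between two diagonal projections of nearly the same size. Comparing diagonal projections is then a matching problem. The squeezing comes from the following result, where $\tau_\mu(h)$ is the integral of the diagonal of $h$ against the mean $\mu$.

\begin{theorem}\label{thm:riesz_intro}
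Let $A$ be as in Theorem \ref{thm:main}, let $h\in A$ be a positive contraction, and let $\eps>0$. There is a set $J\subseteq X$ such that $(h^{1/2}\delta_x)_{x\in J}$ is a Riesz sequence and
\[
 \mu(J)\geq\tau_\mu(h)-\eps\quad\text{for every invariant mean $\mu$ on $X$.}
\]
\end{theorem}

This is a restricted invertibility theorem in the tradition of Bourgain and Tzafriri \cite{BT}, with one set $J$ serving all means. Its main input is the theorem of Marcus, Spielman and Srivastava \cite{MSS}, in the form of selectors introduced by Bownik and Londner \cite{BL}. A selector captures only a small proportion of the available rank. We repeat the selection on successive Schur complements, and the proportion does not deteriorate along the way. For exponential systems, frames near the critical density were obtained from \cite{MSS} by Bownik and van Velthoven \cite{BV}.

The negative result is a consequence of the next theorem, combined with the familiar Euler class obstruction to comparison, cf.\ \cite{Vil}.

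\begin{theorem}\label{thm:corner}
For every $d\geq1$ there are an expander $X$, a projection $p\in\Cu(X)$ and a surjective $*$-homomorphism $p\,\Cu(X)p\to C(\T^d)$.
\end{theorem}

The graphs are a variant of the replacement and zig-zag products of \cite{RVW,ALW}. The element $p$ is a ghost projection cut out by a spectral gap, as in \cite{HLS}.

\subsection{Extensions}
The proof of Theorem \ref{thm:unperforated}(i) uses property A only to approximate $a$ and $b$ by their compressions to the sets where their diagonal entries are bounded below. It therefore applies to all such pairs of elements over any space. We do not characterize the spaces for which the whole Cuntz semigroup is almost unperforated.

\subsection{Outline}
Section \ref{sec:prelim} collects facts on means, traces and matchings. Theorem \ref{thm:riesz_intro} is proved in Section \ref{sec:riesz}. Section \ref{sec:comparison} contains the proofs of Theorems \ref{thm:main} and \ref{thm:unperforated}(i) and the corollaries. The expanders of Theorems \ref{thm:corner} and \ref{thm:unperforated}(ii) are constructed in Section \ref{sec:expander}. Two examples are given in Section \ref{sec:examples}.

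\subsection*{Notation}
The metric on $X$ is denoted by $\rho$ and closed balls by $B(x,R)$. Bounded geometry means that $K_R=\sup_x|B(x,R)|$ is finite for every $R$. For $Y\subseteq X$, we put $N_R(Y)=\bigcup_{y\in Y}B(y,R)$ and write $1_Y$ for the projection onto $\ell^2(Y)$. The set $Y$ is \emph{coarsely dense} if $N_R(Y)=X$ for some $R$. Matrix entries are $a_{xy}=\langle a\delta_y,\delta_x\rangle$, and for positive $h$ and $c>0$ we put
\[
 S_c(h)=\{x\in X: h_{xx}\geq c\}.
\]
Ideals are closed and two-sided, and $T(A)$ is the set of tracial states on $A$.

\section{Preliminaries}\label{sec:prelim}

\subsection{Cuntz comparison}\label{sec:cuntz}
For $a,b\in(A\otimes\K)_+$, the relation $a\precsim b$ means that $x_n^*bx_n\to a$ for some sequence $(x_n)$ in $A\otimes\K$. We use the following standard facts, see \cite{Ror,BH}.
\begin{itemize}
\item If $0\leq a\leq b$, then $a\precsim b$. Moreover, $x^*bx\precsim b$.
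\item If $\|a-b\|<\eps$, then $(a-\eps-t)_+\precsim(b-t)_+$ for all $t\geq0$.
\item We have $a\precsim b$ if and only if for each $\eps>0$ there is $\delta>0$ with $(a-\eps)_+\precsim(b-\delta)_+$.
\item For elements of a corner of $A$, the relation is the same in the corner as in $A$. For projections, it is Murray--von Neumann subequivalence.
\item If $q$ is a normalized $2$-quasitrace, then $a\precsim b$ implies $d_q(a)\leq d_q(b)$.
\end{itemize}
For $b\in(A\otimes\K)_+$, let $b_{[n]}\in M_n(A)$ be its upper left $n\times n$ corner. Then $b_{[n]}\precsim b_{[n+1]}\precsim b$ and $b_{[n]}\to b$. In particular, $d_\tau(b_{[n]})$ increases to $d_\tau(b)$. If $A$ is unital and $b$ is full, then $b_{[n]}$ is full for large $n$.

\subsection{Quasi-local operators}
An operator $a$ on $\ell^2(X)$ has \emph{propagation at most $R$} if $a_{xy}=0$ whenever $\rho(x,y)>R$. It is \emph{quasi-local} if for each $\eps>0$ there is $L$ such that
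\begin{equation}\label{eq:ql}
 \|1_Ya1_Z\|\leq\eps\quad\text{whenever $\rho(y,z)>L$ for all $y\in Y$ and $z\in Z$.}
\end{equation}
In Sections \ref{sec:prelim}--\ref{sec:comparison}, $A$ denotes a $C^*$-algebra with $\Cu(X)\subseteq A\subseteq\Cq(X)$. Note that $M_n(A)$ is an algebra of the same kind over $X\times\{1,\dots,n\}$.

\begin{lemma}\label{lem:separated}
Suppose that $a$, $\eps$ and $L$ satisfy \eqref{eq:ql}, and that distinct points of $J\subseteq X$ are at distance greater than $L$. Then $1_Ja1_J$ differs from its diagonal part by at most $4\eps$ in norm.
\end{lemma}

\begin{proof}
We may assume that $J$ is finite. The off-diagonal part is then four times the average of $1_Za1_{J\setminus Z}$ over all subsets $Z\subseteq J$.
\end{proof}

\begin{lemma}\label{lem:support}
Let $a,h\in A_+$, with $a$ in the ideal generated by $h$. For each $c'>0$ there are $c,R>0$ with $S_{c'}(a)\subseteq N_R(S_c(h))$. In particular, if $h$ is full, then $S_c(h)$ is coarsely dense for some $c>0$.
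\end{lemma}

\begin{proof}
Choose $y_1,\dots,y_m\in A$ with $\|a-\sum_iy_i^*hy_i\|<c'/2$, and put $\beta=(c'/2m)^{1/2}$. By quasi-locality there is $R$ such that $\|h^{1/2}\|\,\|1_{X\setminus B(x,R)}y_i\delta_x\|\leq\beta/2$ for all $x$ and $i$. If $x\in S_{c'}(a)$, then $\|h^{1/2}y_i\delta_x\|\geq\beta$ for some $i$. Hence
\[
 \beta/2\leq\|h^{1/2}1_{B(x,R)}y_i\delta_x\|\leq K_R\,\|y_i\|\max_{z\in B(x,R)}h_{zz}^{1/2}.
\]
This proves the first assertion. The second is the case $a=1$.
\end{proof}

\subsection{Invariant means and matchings}
A \emph{partial translation} is a bijection $t\colon D\to t(D)$ between subsets of $X$ with bounded displacement, that is, with $\sup_x\rho(x,t(x))<\infty$. It induces a partial isometry in $\Cu(X)$ from $1_D$ to $1_{t(D)}$. An \emph{invariant mean} is a finitely additive probability measure $\mu$ on all subsets of $X$ such that $\mu(D)=\mu(t(D))$ for every partial translation. If a map $Y\to Z$ has bounded displacement and is at most $m$-to-one, then $Y$ is a union of $m$ sets on which the map is a partial translation. Consequently,
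\begin{equation}\label{eq:mtoone}
 \mu(Y)\leq m\,\mu(Z)\qquad\text{and}\qquad 1_Y\precsim 1_Z^{\oplus m}.
\end{equation}

The next two lemmas are essentially known; compare \cite{Roe,ALLW} for the first and \cite{Why} for the second.

\begin{lemma}\label{lem:trace}
For every invariant mean $\mu$, the formula $\tau_\mu(a)=\int_Xa_{xx}\,d\mu(x)$ defines a tracial state on $A$.
\end{lemma}

\begin{proof}
Clearly $\tau_\mu$ is a state. The set $\{(x,y):\rho(x,y)\leq R\}$ is a finite disjoint union of graphs of partial translations. Invariance therefore gives
\[
 \int_X\sum_{y\in B(x,R)}|a_{yx}|^2\,d\mu(x)=\int_X\sum_{x\in B(y,R)}|a_{yx}|^2\,d\mu(y).
\]
By quasi-locality, the integrands converge uniformly to $(a^*a)_{xx}$ and $(aa^*)_{yy}$ as $R\to\infty$. Thus $\tau_\mu(a^*a)=\tau_\mu(aa^*)$.
\end{proof}

\begin{lemma}\label{lem:hall}
Let $I,J\subseteq X$. If $J$ is coarsely dense and $\mu(I)<\mu(J)$ for every invariant mean $\mu$, then $1_I\precsim1_J$.
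\end{lemma}

\begin{proof}
Choose $R$ with $N_R(J)=X$. Suppose that no partial translation maps $I$ into $J$. By Hall's marriage theorem for locally finite graphs \cite{Hall}, for each $n\geq1$ there is a finite set $F\subseteq I$ with $|J\cap N_{R+n^2}(F)|<|F|$. Every point of $N_{n^2}(F)$ is within distance $R$ of $J\cap N_{R+n^2}(F)$, so $|N_{n^2}(F)|\leq K_R|F|$. Hence there is $0\leq j<n$ with
\[
 |N_{(j+1)n}(F)\setminus N_{jn}(F)|\leq K_R|F|/n .
\]
The set $W_n=N_{jn}(F)$ then satisfies
\[
 |N_n(W_n)\setminus W_n|\leq K_R|W_n|/n,\qquad |J\cap W_n|<|F|\leq|I\cap W_n|.
\]
By the first inequality, any weak$^*$ cluster point $\mu$ of the uniform measures on the sets $W_n$ is an invariant mean. By the second, $\mu(J)\leq\mu(I)$. This is a contradiction.
\end{proof}

\section{Riesz sequences near the critical density}\label{sec:riesz}

\begin{definition}
Let $h$ be a positive operator on $\ell^2(X)$. We call $J\subseteq X$ a \emph{Riesz set} for $h$ if $1_Jh1_J\geq c1_J$ for some $c>0$. Equivalently, $(h^{1/2}\delta_x)_{x\in J}$ is a Riesz sequence.
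\end{definition}

\subsection{Selectors}
We use the following theorem. It is stated in \cite{MSS} with $\sum_i\E v_iv_i^*=1$, and the version below follows by adding deterministic vectors of small norm.

\begin{theorem}[{\cite[Theorem 1.4]{MSS}}]\label{thm:MSS}
Let $\alpha>0$, and let $v_1,\dots,v_m$ be independent random vectors in $\mathbb{C}^n$, each taking finitely many values. If $\sum_i\E v_iv_i^*\leq1$ and $\E\|v_i\|^2\leq\alpha$ for all $i$, then $\|\sum_iv_iv_i^*\|\leq(1+\sqrt\alpha)^2$ with positive probability.
\end{theorem}

The next lemma is a version of the selector theorem of Bownik and Londner \cite{BL}. We include the short proof.

\begin{lemma}\label{lem:selector}
Let $h$ be a positive contraction on $\ell^2(X)$, let $0<\eta<1$, and let $r\geq16/\eta^2$ be an integer. Let $(C_i)$ be a family of disjoint $r$-element subsets of $S_\eta(h)$. There is a set $J$, consisting of one point from each $C_i$, with $1_Jh1_J\geq\frac\eta4\,1_J$.
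\end{lemma}

\begin{proof}
By compactness of $\prod_iC_i$, we may assume that the family is finite. Let $C=\bigcup_iC_i$, and consider $M=1_C(1-h)1_C$ on $\ell^2(C)$. Choose $x_i\in C_i$ uniformly and independently, and put $v_i=\sqrt r\,M^{1/2}\delta_{x_i}$. Then $\sum_i\E v_iv_i^*=M\leq1$ and $\|v_i\|^2\leq r(1-\eta)$. For $J=\{x_i\}$ we have $\|\sum_iv_iv_i^*\|=r\|1_JM1_J\|$. By Theorem \ref{thm:MSS}, some choice satisfies
\[
 \|1_JM1_J\|\leq\big(r^{-1/2}+\sqrt{1-\eta}\,\big)^2\leq\big(\tfrac\eta4+1-\tfrac\eta2\big)^2\leq1-\tfrac\eta4 .\qedhere
\]
\end{proof}

In the following lemma it is important that $r$ does not depend on $h$.

\begin{lemma}\label{lem:step}
Let $h\in A$ be a positive contraction, and let $\eta$ and $r$ be as in Lemma \ref{lem:selector}. There is a Riesz set $J\subseteq S_\eta(h)$ for $h$ such that $\mu(S_\eta(h))\leq2r\,\mu(J)$ for every invariant mean $\mu$.
\end{lemma}

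\begin{proof}
Choose $L>0$ such that \eqref{eq:ql} holds for $h$ with $\eps=\eta/32$. Make $S=S_\eta(h)$ into a graph by joining points at distance at most $L$. Let $S'$ be the union of the components with at least $r$ points, and let $S''=S\setminus S'$.

Take a maximal set $P\subseteq S'$ whose points are at mutual distance greater than $2rL$, and assign each point of $S'$ to a nearest point of $P$. The resulting classes have diameter at most $4rL$. For $y\in P$, at least $r$ points of $S'$ lie within distance $(r-1)L$ of $y$, and all of these are assigned to $y$. We can therefore split the classes into cells having between $r$ and $2r-1$ points. Lemma \ref{lem:selector}, applied to an $r$-element subset of each cell, gives a set $J'$ that contains one point of each cell and satisfies $1_{J'}h1_{J'}\geq\frac\eta41_{J'}$.

Let $J''$ consist of one point from each component of $S''$. These points are at distance greater than $L$ from one another and from $J'$. Lemma \ref{lem:separated} gives $1_{J''}h1_{J''}\geq(\eta-4\eps)1_{J''}$, and \eqref{eq:ql} gives $\|1_{J'}h1_{J''}\|\leq\eps$. Hence $J=J'\cup J''$ satisfies $1_Jh1_J\geq(\frac\eta4-\eps)1_J$.

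Finally, send each point of $S$ to the chosen point in its cell or in its component. This map has bounded displacement and is at most $2r$-to-one, so \eqref{eq:mtoone} applies.
\end{proof}

\subsection{Schur complements}
Let $J$ be a Riesz set for a positive contraction $h\in A$. Since $1_J\in A$, the element
\[
 v=h^{1/2}1_J(1_Jh1_J)^{-1/2}
\]
belongs to $A$, where the inverse is taken in $1_JA1_J$. It satisfies $v^*v=1_J$, and $P_J=vv^*$ is the projection onto $h^{1/2}\ell^2(J)$. The \emph{Schur complement}
\[
 h^J=h^{1/2}(1-P_J)h^{1/2}
\]
is a positive contraction in $A$. It vanishes on $\ell^2(J)$ and decreases when $J$ is enlarged. For every invariant mean $\mu$, Lemma \ref{lem:trace} gives
\begin{equation}\label{eq:schur}
 \tau_\mu(h)-\tau_\mu(h^J)=\tau_\mu(P_JhP_J)\leq\tau_\mu(P_J)=\mu(J).
\end{equation}

\begin{lemma}\label{lem:union}
If $J$ is a Riesz set for $h$ and $J'$ is a Riesz set for $h^J$, then $J\cap J'=\emptyset$ and $J\cup J'$ is a Riesz set for $h$.
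\end{lemma}

\begin{proof}
The sets are disjoint because $h^J$ vanishes on $\ell^2(J)$. Let $\kappa>0$ be such that $\kappa^2$ is a lower bound for both Riesz sets. Take $\xi\in\ell^2(J)$ and $\xi'\in\ell^2(J')$, and put $\zeta=h^{1/2}(\xi+\xi')$. Then
\[
 \kappa\|\xi'\|\leq\|(1-P_J)h^{1/2}\xi'\|=\|(1-P_J)\zeta\|\leq\|\zeta\|,
 \qquad
 \kappa\|\xi\|\leq\|h^{1/2}\xi\|\leq\|\zeta\|+\|\xi'\|.
\]
Thus $\|\xi+\xi'\|$ is bounded by a constant times $\|\zeta\|$.
\end{proof}

Theorem \ref{thm:riesz_intro} is the case $J_0=\emptyset$ of the following result.

\begin{theorem}\label{thm:riesz}
Let $h\in A$ be a positive contraction, let $J_0$ be a Riesz set for $h$, and let $0<\eps<1$. There is a Riesz set $J\supseteq J_0$ for $h$ such that $\mu(J)\geq\tau_\mu(h)-\eps$ for every invariant mean $\mu$.
\end{theorem}

\begin{proof}
Put $\eta=\eps/2$, and fix integers $r\geq16/\eta^2$ and $m\geq4r/\eps$. We construct Riesz sets $J_0\subseteq J_1\subseteq\dots\subseteq J_m$ for $h$. Given $J_i$, apply Lemma \ref{lem:step} to $h^{J_i}$, and let $J_{i+1}$ be the union of $J_i$ with the resulting set. It is a Riesz set for $h$ by Lemma \ref{lem:union}.

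The sets $S_i=S_\eta(h^{J_i})$ decrease with $i$. For every invariant mean $\mu$ we therefore have
\[
 m\,\mu(S_m)\leq\sum_{i=0}^{m-1}\mu(S_i)\leq2r\sum_{i=0}^{m-1}\mu(J_{i+1}\setminus J_i)\leq2r .
\]
The diagonal of $h^{J_m}$ is at most $1$ on $S_m$ and less than $\eta$ elsewhere. Hence $\tau_\mu(h^{J_m})\leq2r/m+\eta\leq\eps$, and \eqref{eq:schur} shows that $J=J_m$ is as required.
\end{proof}

\section{Strict comparison}\label{sec:comparison}

\subsection{Comparison with diagonal projections}
For $\eps>0$, let $f_\eps(t)=\min(t/\eps,1)$. For $a\in A_+$ and $\tau\in T(A)$, we have
\[
 d_\tau((a-\eps)_+)\leq\tau(f_\eps(a))\leq d_\tau(a),
\]
and $\tau(f_\eps(a))$ increases to $d_\tau(a)$ as $\eps$ decreases to $0$.

\begin{proposition}\label{prop:squeeze}
Let $a\in A_+$, $\eps>0$ and $0<\eta<1$. There are sets $I,J\subseteq X$ with $(a-\eps)_+\precsim1_I$ and $1_J\precsim a$ such that
\[
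 \mu(I)-\eta\leq\tau_\mu(f_\eps(a))\leq\mu(J)+\eta
\]
for every invariant mean $\mu$. If $a$ is full, then $J$ can be chosen coarsely dense.
\end{proposition}

\begin{proof}
Apply Theorem \ref{thm:riesz} to $h=f_\eps(a)$. The resulting set $J$ satisfies the required inequality, and $1_J\precsim1_Jh1_J\precsim h\precsim a$. If $a$ is full, then so is $h$, and Lemma \ref{lem:support} gives $c>0$ such that $S_c(h)$ is coarsely dense. For large $L$, a maximal subset of $S_c(h)$ with mutual distances greater than $L$ is a Riesz set for $h$, by Lemma \ref{lem:separated}. It is coarsely dense, and we take it as the initial set $J_0$.

To find $I$, apply Theorem \ref{thm:riesz} to $k=1-f_\eps(a)$. Let $I$ be the complement of the resulting Riesz set $J'$. Then $\mu(I)\leq1-\tau_\mu(k)+\eta=\tau_\mu(f_\eps(a))+\eta$. Put $e=(a-\eps)_+^{1/2}$, so that $k^{1/2}e=0$. There is $\kappa>0$ such that every $\xi$ in the range of $e$ satisfies
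\[
 \kappa\|1_{J'}\xi\|\leq\|k^{1/2}1_{J'}\xi\|=\|k^{1/2}1_I\xi\|\leq\|1_I\xi\|.
\]
Thus $e^2\leq(1+\kappa^{-2})\,e1_Ie$, which gives $(a-\eps)_+\precsim1_I$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
(i) It suffices to prove $(a_{[m]}-\eps)_+\precsim b$ for all $m$ and $\eps>0$. For every $\tau\in T(A)$ we have $\tau(f_\eps(a_{[m]}))<d_\tau(b)$. Hence the open sets
\[
 \{\tau\in T(A):\tau(f_\eps(a_{[m]}))<d_\tau(b_{[n]})\}
\]
increase with $n$ and cover the compact space $T(A)$. One of them is therefore all of $T(A)$, and we may take $n\geq m$ so large that $b_{[n]}$ is also full. Replacing $A$ by $M_n(A)$, we are reduced to proving $(a-\eps)_+\precsim b$ for $a,b\in A_+$ with $b$ full and
\[
 \tau(f_\eps(a))<d_\tau(b)\quad\text{for all }\tau\in T(A).
\]
A second use of compactness gives $\delta>0$ and $0<\eta<1$ such that
\[
 \tau(f_\eps(a))+2\eta<\tau(f_\delta(b))\quad\text{for all }\tau\in T(A).
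\]
By Proposition \ref{prop:squeeze}, there are a set $I$ and a coarsely dense set $J$ with $(a-\eps)_+\precsim1_I$, $1_J\precsim b$ and
\[
 \mu(I)\leq\tau_\mu(f_\eps(a))+\eta<\tau_\mu(f_\delta(b))-\eta\leq\mu(J)
\]
for every invariant mean $\mu$. Lemma \ref{lem:hall} gives $1_I\precsim1_J$, and so $(a-\eps)_+\precsim b$.

(ii) Let $q$ be a normalized $2$-quasitrace. It is linear on the commutative algebra $\ell^\infty(X)$ and agrees on equivalent projections. Hence $\mu(Y)=q(1_Y)$ defines an invariant mean. For $a\in A_+$ and $I,J$ as in Proposition \ref{prop:squeeze},
\[
 d_q((a-\eps)_+)\leq\mu(I)\leq d_{\tau_\mu}(a)+\eta,
 \qquad
 d_q(a)\geq\mu(J)\geq\tau_\mu(f_\eps(a))-\eta .
\]
Letting $\eta$ and $\eps$ tend to zero gives $d_q=d_{\tau_\mu}$ on $A_+$. Since $q(a)=\int_0^\infty d_q((a-t)_+)\,dt$, and likewise for $\tau_\mu$, we conclude that $q=\tau_\mu$.
\end{proof}

\subsection{Spaces with property A}
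By \cite{BNSWW,Sako1}, property A is equivalent to the \emph{operator norm localization property}. This means that for every $R$ there is $D$ such that each operator $T$ of propagation at most $R$ satisfies $\|T\|\leq2\|T\xi\|$ for some unit vector $\xi$ whose support has diameter at most $D$.

\begin{lemma}\label{lem:visible}
Suppose that $X$ has property A. Let $b\in\Cu(X)_+$ and $\eps>0$. There is $c>0$ such that $\|b-1_Yb1_Y\|<\eps$ for every set $Y\supseteq S_c(b)$.
\end{lemma}

\begin{proof}
We may assume that $\|b\|\leq1$. Given $\delta>0$, choose $b'$ of finite propagation with $\|b-b'\|\leq\delta$, and let $D$ correspond to its propagation. Let $Y\supseteq S_c(b)$ and $Z=X\setminus Y$. Since $\|b\delta_x\|\leq\sqrt c$ for $x\in Z$, every unit vector $\xi$ with support of diameter at most $D$ satisfies $\|b1_Z\xi\|\leq\sqrt{cK_D}$. Applying norm localization to $b'1_Z$ gives
\[
 \|b1_Z\|\leq\delta+2\big(\delta+\sqrt{cK_D}\big).
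\]
As $\|b-1_Yb1_Y\|\leq2\|b1_Z\|$, it remains to take first $\delta$ and then $c$ small.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:unperforated}(i)]
Let $A=\Cu(X)$, and suppose that $a^{\oplus(k+1)}\precsim b^{\oplus k}$. For any $m$ and $\eps>0$, the facts in Section \ref{sec:cuntz} give $n\geq m$ with $(a_{[m]}-\eps)_+^{\oplus(k+1)}\precsim b_{[n]}^{\oplus k}$. Since $X\times\{1,\dots,n\}$ has property A, we may assume that $a,b\in A_+$ and $a\neq0$.

Fix $\eps>0$, and choose $\delta>0$ with $(a-\eps)_+^{\oplus(k+1)}\precsim(b-\delta)_+^{\oplus k}$. Choose $c'$ for $a$ and $\eps$ according to Lemma \ref{lem:visible}, so small that $S_{c'}(a)\neq\emptyset$. By Lemma \ref{lem:support}, there are $c$ and $R$ with $S_{c'}(a)\subseteq N_R(S_c(b))$. After decreasing $c$, we may assume that it also satisfies Lemma \ref{lem:visible} for $b$ and $\delta$. Put
\[
 Y=S_{c'}(a)\cup S_c(b),\qquad a_Y=1_Ya1_Y,\qquad b_Y=1_Yb1_Y .
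\]
Then $\|a-a_Y\|<\eps$ and $\|b-b_Y\|<\delta$. Consequently,
\begin{equation}\label{eq:corner}
 (a_Y-2\eps)_+^{\oplus(k+1)}\precsim b_Y^{\oplus k},
\end{equation}
and this relation holds in the corner $1_YA1_Y=\Cu(Y)$.

The set $S_c(b_Y)=S_c(b)$ is coarsely dense in $Y$. By Lemma \ref{lem:separated}, it contains a Riesz set $J$ for $b_Y$ that is coarsely dense in $Y$. It follows from \eqref{eq:mtoone} that $1_Y\precsim1_J^{\oplus N}\precsim b_Y^{\oplus N}$ for some $N$. Thus $b_Y$ is full in $\Cu(Y)$, and $0<d_\tau(b_Y)\leq1$ for every tracial state $\tau$ on $\Cu(Y)$. By \eqref{eq:corner}, $d_\tau((a_Y-2\eps)_+)<d_\tau(b_Y)$. Theorem \ref{thm:main} for the space $Y$ now gives
\[
 (a-3\eps)_+\precsim(a_Y-2\eps)_+\precsim b_Y\precsim b .
\]
Since $\eps$ was arbitrary, $a\precsim b$.
\end{proof}

\subsection{Quotients, frames and Riesz sequences}

\begin{corollary}\label{cor:quotient}
Theorem \ref{thm:main}(i) holds for every non-zero quotient $A/\mathcal I$.
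\end{corollary}

\begin{proof}
Let $a,b$ satisfy the hypotheses in the quotient. We may assume that $a\in M_n(A/\mathcal I)$. Choose positive lifts $\tilde a\in M_n(A)$ and $\tilde b\in A\otimes\K$, and fix $\eps>0$. For $c\in(\mathcal I\otimes\K)_+$, the set
\[
 U_c=\{\tau\in T(A):\tau(f_\eps(\tilde a))<d_\tau(\tilde b\oplus c)\}
\]
is open. A trace that vanishes on $\mathcal I$ lies in $U_0$. Any other trace lies in $U_c$ when $c$ is a large direct sum of copies of a suitable element of $\mathcal I_+$. By compactness, a finite direct sum gives one $c$ with $U_c=T(A)$. As $b$ is full in the quotient, we can enlarge $c$ so that $\tilde b\oplus c$ is full. Theorem \ref{thm:main} gives $(\tilde a-\eps)_+\precsim\tilde b\oplus c$, and hence $(a-\eps)_+\precsim b$.
\end{proof}

Call a family $(g_\lambda)_{\lambda\in\Lambda}$ in $\ell^2(X)$, indexed by a set $\Lambda\subseteq X$, \emph{local} if it is bounded in norm and there is $R$ such that each $g_\lambda$ is supported in $B(\lambda,R)$. The passage from comparison of projections to frames and Riesz sequences below follows the scheme used for lattice orbits in \cite{BEV}.

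\begin{corollary}\label{cor:frames}
Let $p\in A$ be a projection, and let $\Lambda\subseteq X$.
\begin{enumerate}[(i)]
\item If $\Lambda$ is coarsely dense and $\mu(\Lambda)>\tau_\mu(p)$ for all invariant means $\mu$, there is a local family such that $(pg_\lambda)_{\lambda\in\Lambda}$ is a frame for $p\ell^2(X)$.
\item If $p$ is full and $\mu(\Lambda)<\tau_\mu(p)$ for all invariant means $\mu$, there is a local family such that $(pg_\lambda)_{\lambda\in\Lambda}$ is a Riesz sequence.
\end{enumerate}
Here we assume that $A=\Cu(X)$. In both cases, the corresponding non-strict inequalities are necessary.
\end{corollary}

\begin{proof}
Local families are exactly the families $(w\delta_\lambda)_{\lambda\in\Lambda}$ with $w=w1_\Lambda$ a bounded operator of finite propagation. In case (i), Theorem \ref{thm:main} gives $v\in A$ with $vv^*=p$ and $v^*v\leq1_\Lambda$. Choose $w$ as above with $\|w-v\|\leq1/2$. Then $\|w^*\xi\|\geq\|\xi\|/2$ for $\xi\in p\ell^2(X)$, which is the lower frame bound. In case (ii), take $v$ with $v^*v=1_\Lambda$ and $vv^*\leq p$. The same approximation gives $\|pw\xi\|\geq\|\xi\|/2$ for $\xi\in\ell^2(\Lambda)$.

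Conversely, a frame as in (i) gives $pww^*p\geq cp$ for some $c>0$, so $p\precsim1_\Lambda$. A Riesz sequence as in (ii) gives $w^*pw\geq c1_\Lambda$, so $1_\Lambda\precsim p$.
\end{proof}

\section{Perforation over an expander}\label{sec:expander}

\subsection{Construction of the graphs}
Fix $d\geq1$. Let $G=\mathrm{SL}_3(\Z)$, let $\Sigma$ be a finite symmetric generating set, and let $G_n$ be the ball of radius $n$. We use that $G$ is residually finite and has property (T).

For $n\geq100$, put $E_n=(\Z/n\Z)^d$ and $\Omega_n=\{\pm1\}^{E_n}$. The set $\Omega_n$ is a group under pointwise multiplication, and $\Z^d$ acts on it by the automorphisms $(\theta_t\omega)(e)=\omega(e+t)$. Let $\nu_n$ be the product measure on $\Omega_n$ for which each coordinate equals $-1$ with probability $1/4$. Below, $\E$ denotes the uniform average over the variables indicated.

\begin{lemma}\label{lem:labels}
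There are a finite quotient $W_n$ of $G$ and a map $s\colon W_n\to\Omega_n$ such that, for every function $\Phi$ on $\Omega_n^{G_n}$,
\begin{equation}\label{eq:iid}
 \Big|\,\E_{w\in W_n}\Phi\big((s(gw))_{g\in G_n}\big)-\int\Phi\,d\nu_n^{\otimes G_n}\Big|\leq\frac{\|\Phi\|_\infty}{n}.
\end{equation}
\end{lemma}

\begin{proof}
Let $W$ be a finite quotient into which $G_n$ injects, and choose the values $s(w)$ independently with law $\nu_n$. The frequency of a given pattern in $\Omega_n^{G_n}$ has the correct expectation. The patterns at $w$ and $w'$ are independent unless $G_nw$ meets $G_nw'$, so the variance of the frequency is at most $|G_n|^2/|W|$. There are finitely many patterns, and Chebyshev's inequality gives the claim when $|W|$ is large enough.
\end{proof}

Let $X_n=\Omega_n\times W_n$, and consider the permutations
\[
 \alpha_g(\omega,w)=(\omega,gw),\qquad
 \beta(\omega,w)=(\omega s(w),w),\qquad
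 \theta_t(\omega,w)=(\theta_t\omega,w).
\]
The edges of $X_n$ are given by $\alpha_g$ for $g\in\Sigma$, by the involution $\beta$, and by $\theta_t$ for $t$ a standard basis vector of $\Z^d$ or its negative. We call these permutations the \emph{generators}. The degrees are bounded independently of $n$.

For $S\subseteq E_n$, let $\chi_S(\omega)=\prod_{e\in S}\omega(e)$ and $\lambda_S=\E_w\chi_S(s(w))$. By \eqref{eq:iid},
\begin{equation}\label{eq:eigen}
 |\lambda_S-2^{-|S|}|\leq1/n .
\end{equation}
In particular, no non-trivial character of $\Omega_n$ is trivial on $s(W_n)$. Thus $s(W_n)$ generates $\Omega_n$, and $X_n$ is connected. Let $X$ be a coarse disjoint union of the graphs $X_n$. This means that the metric restricts to the path metric on each $X_n$, and that the distance from $X_n$ to its complement tends to infinity. The space $X$ has bounded geometry.

We normalize the inner product of $\ell^2(X_n)$ by $|X_n|$, and regard $\chi_S$ as a function on $X_n$. For a word $\pi$ in the generators, put $U_\pi\xi=\xi\circ\pi$. Let $Q$ be the projection of $\ell^2(X)$ onto the functions that do not depend on $w$ in any block. By property (T), it is the spectral projection of $\sum_{g\in\Sigma}(1-U_{\alpha_g})$ at the isolated point $0$. Hence $Q\in\Cu(X)$.

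The functions $\chi_S$, over all blocks, form an orthonormal basis of the range of $Q$, and
\[
 QU_\beta Q\chi_S=\lambda_S\chi_S .
\]
By \eqref{eq:eigen}, the eigenvalue $\lambda_S$ equals $1$ if $S=\emptyset$, lies in $[0.49,0.51]$ if $|S|=1$, and is at most $0.26$ otherwise. This has two consequences.

First, the graphs $X_n$ form an expander. Indeed, a unit vector that is almost fixed by all generators is close to the range of $Q$ and almost fixed by $QU_\beta Q$. It is therefore close to a constant function, uniformly in $n$.

Second, the spectral projection $p$ of $QU_\beta Q$ for the interval $[0.4,0.6]$ belongs to $\Cu(X)$. It has the form $p=\bigoplus_np_n$, where $p_n$ projects onto the span of the coordinate functions $\chi_e(\omega,w)=\omega(e)$, $e\in E_n$.

\subsection{Compressions of finite propagation operators}
Identify $p_n\B(\ell^2(X_n))p_n$ with $M_{n^d}(\mathbb{C})$, and let $\|\cdot\|_2$ be the norm associated with the normalized trace. For $t\in\Z^d$, let $V_t=U_{\theta_t}p$, so that $V_t\chi_e=\chi_{e+t}$.

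\begin{lemma}\label{lem:compress}
Let $\pi$ be a word in the generators, and let $f\in\ell^\infty(X)$. There are $t\in\Z^d$ and a bounded sequence of scalars $(c_n)$ such that
\[
 \|p_nfU_\pi p_n-c_nV_tp_n\|_2\to0 .
\]
\end{lemma}

\begin{proof}
Let $R$ be the length of $\pi$. We may assume that $n\geq R$ and $\|f\|_\infty\leq1$. Induction on $R$ shows that
\[
 \pi(\omega,w)=\Big(\theta_t\omega\cdot\prod_{j=1}^{\ell}\theta_{t_j}s(g_jw),\ gw\Big),
\]
where $\ell\leq R$, and where $t,t_j\in\Z^d$ and $g,g_j\in G_R$ depend only on the word. Therefore
\[
 U_\pi\chi_e=\psi_e\,\chi_{e+t},\qquad\text{where }\ \psi_e(w)=\prod_{j=1}^\ell s(g_jw)(e+t_j)\in\{\pm1\}.
\]
The matrix of $y=p_nfU_\pi p_n$ has entries
\[
 y_{e',e}=\E_w\,\E_\omega\big[f(\omega,w)\,\psi_e(w)\,\omega(e+t)\,\omega(e')\big].
\]

Consider first the entries with $e'\neq e+t$. The functions $\omega\mapsto\omega(e+t)\omega(e')$ run through an orthonormal system, each member occurring twice. The inequalities of Jensen and Bessel give
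\begin{equation}\label{eq:off}
 \sum_{e'\neq e+t}|y_{e',e}|^2\leq\E_w\sum_{e'\neq e+t}\big|\E_\omega[f(\omega,w)\,\omega(e+t)\,\omega(e')]\big|^2\leq2 .
\end{equation}

For the remaining entries, put $F(w)=\E_\omega f(\omega,w)$. Let $m_n$ be the expectation of $\psi_e$ when the variables $(s(gw))_{g\in G_n}$ are replaced by independent variables with law $\nu_n$. It does not depend on $e$, since $\nu_n$ is translation invariant. Put $\varphi_e=\psi_e-m_n$ and $c_n=m_n\E_wF$. Then $|\varphi_e|\leq2$, $|c_n|\leq1$ and
\[
 y_{e+t,e}-c_n=\E_w[F\varphi_e].
\]
For a given $e$, all but at most $R^2$ elements $e'\in E_n$ satisfy $e+t_i\neq e'+t_j$ for all $i,j$. For such $e'$, the variables $\varphi_e$ and $\varphi_{e'}$ are independent and centred in the product model. Hence \eqref{eq:iid} gives $|\E_w\varphi_e\varphi_{e'}|\leq4/n$. The Gram matrix of $(\varphi_e)$ thus has absolute row sums at most $4R^2+4n^{d-1}$, and its norm obeys the same bound. It follows that
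\begin{equation}\label{eq:on}
 \sum_{e\in E_n}|y_{e+t,e}-c_n|^2\leq4R^2+4n^{d-1}.
\end{equation}
Adding \eqref{eq:off} and \eqref{eq:on} and dividing by $n^d$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:corner}]
Fix a free ultrafilter, and let $\mathcal M$ be the tracial ultraproduct of the algebras $M_{n^d}(\mathbb{C})$. An operator of finite propagation commutes with $1_{X_n}$ for large $n$. Hence $\|[T,1_{X_n}]\|\to0$ for every $T\in\Cu(X)$, and
\[
 \Theta\colon p\,\Cu(X)p\to\mathcal M,\qquad\Theta(T)=(p_nTp_n)_n,
\]
is a $*$-homomorphism. The unitaries $\Theta(V_t)$ form a representation of $\Z^d$ and have trace zero for $t\neq0$. As the trace of $\mathcal M$ is faithful, they generate a $C^*$-algebra $C\cong C^*_r(\Z^d)\cong C(\T^d)$.

Let $T$ have propagation at most $R$. For large $n$, each pair of points of $X_n$ at distance at most $R$ has the form $(x,\pi(x))$ for a word $\pi$ of length at most $R$. Choosing one such word for each pair, we can write $T$ on all but finitely many blocks as a finite sum $\sum_\pi f_\pi U_\pi$ with $f_\pi\in\ell^\infty(X)$. By Lemma \ref{lem:compress}, $\Theta(pTp)$ is a linear combination of the unitaries $\Theta(V_t)$. By density, the range of $\Theta$ equals $C$.
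\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:unperforated}(ii)]
Take $d=4$. Pull back a line bundle of degree one along the two projections $\T^4=\T^2\times\T^2\to\T^2$. Let $q\in M_N(C(\T^4))$ be a projection representing the direct sum of the two pullbacks. The second Chern class of this rank-two bundle is non-zero. It therefore has no nowhere vanishing section, which means that $1\not\precsim q$. On the other hand, every complex bundle of rank at least three over $\T^4$ has a nowhere vanishing section. Applying this four times to a bundle of rank six gives $1^{\oplus4}\precsim q^{\oplus3}$.

Put $B=p\,\Cu(X)p$, and lift $q$ to a positive element $b\in M_N(B)$. There is a rectangular matrix $x$ over $B$ such that $\Theta(x^*b^{\oplus3}x)=1^{\oplus4}$. The element $c=|p^{\oplus4}-x^*b^{\oplus3}x|$ lies in $M_4(\ker\Theta)$, and
\[
 p^{\oplus4}\leq x^*b^{\oplus3}x+c\precsim b^{\oplus3}\oplus c\precsim(b\oplus c)^{\oplus3}.
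\]
If $p\precsim b\oplus c$ held in $\Cu(X)$, it would hold in the corner $B$. Applying $\Theta$ would then give $1\precsim q$, which is false.
\end{proof}

\section{Examples}\label{sec:examples}

The first example shows that the fullness assumption in Theorem \ref{thm:main} is needed, even in asymptotic dimension one.

\begin{example}[A tree with a ray]\label{ex:full}
Let $X$ be obtained by attaching a ray $Y$ to a $3$-regular tree $Z$. Initial segments of the ray give rise to invariant means. The set $Z$ admits a paradoxical decomposition by partial translations, so every invariant mean gives it measure zero. By Theorem \ref{thm:main}(ii),
\[
 d_\tau(1_Z)=0<1=d_\tau(1_Y)\quad\text{for all }\tau\in T(\Cu(X)).
\]
However, $Z$ is not contained in a bounded neighbourhood of $Y$. By Lemma \ref{lem:support}, $1_Z$ does not belong to the ideal generated by $1_Y$, and so $1_Z\not\precsim1_Y$.
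\end{example}

The second example concerns non-exact algebras with traces.

\begin{example}[Box spaces]
Let $\Gamma$ be an infinite finitely generated group, and let $\Gamma_1\supseteq\Gamma_2\supseteq\cdots$ be normal subgroups of finite index with trivial intersection. Let $X$ be a coarse disjoint union of the Cayley graphs of the groups $\Gamma/\Gamma_n$, with edges given by left multiplication by a fixed finite generating set. Left translation defines a $*$-homomorphism $\sigma\colon C^*(\Gamma)\to\Cu(X)$. If $\Gamma$ is not amenable, then $X$ does not have property A \cite{Roe}.

Each non-trivial element of $\Gamma$ has finitely many fixed points in $X$, and invariant means vanish on finite sets. Hence $\tau_\mu\circ\sigma$ is the canonical trace $\tau_\Gamma$ for every invariant mean $\mu$. The set $\Lambda=\bigsqcup_n\Gamma_1/\Gamma_n$ has $[\Gamma:\Gamma_1]$ translates that partition $X$. It is therefore coarsely dense, and $\mu(\Lambda)=[\Gamma:\Gamma_1]^{-1}$ for every $\mu$. Theorem \ref{thm:main} gives
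\[
 \sigma(a)\precsim1_\Lambda\quad\text{whenever $a\in C^*(\Gamma)_+$ and }\ d_{\tau_\Gamma}(a)<[\Gamma:\Gamma_1]^{-1}.
\]
For instance, let $\Delta$ be the graph Laplacian, and let $E$ be a closed interval whose spectral measure on $\Gamma$ is less than $[\Gamma:\Gamma_1]^{-1}$. Take $a=f(\Delta)$, where $f\geq0$ is continuous, equals $1$ on $E$, and is supported in a slightly larger interval. Approximation by operators of finite propagation, as in the proof of Corollary \ref{cor:frames}, shows that the spectral subspace of $\Gamma/\Gamma_n$ for $E$ can be sampled stably by one local functional at each point of $\Gamma_1/\Gamma_n$. Both the support radius of the functionals and the sampling bounds are independent of $n$.
\end{example}

\end{document}
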